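\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\E}{\mathbb E}\newcommand{\bP}{\mathbb P}\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}\newcommand{\Po}{\operatorname{Po}}
\title{Conflict-free hypergraph matchings beyond the nibble barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Glock, Joos, Kim, K\"uhn and Lichev showed that an almost $d$-regular $k$-uniform hypergraph on $n$ vertices has a matching that avoids a given system of conflicts and misses at most $d^{-\eps^3}n$ vertices, provided that the relevant codegrees save a factor $d^{\eps}$. Under the same degree and codegree conditions, we reduce the leftover to $d^{-2\eps/(k-1)+o(1)}n$ for $k\ge5$ and to $d^{-\eps/2+o(1)}n$ for $k\le4$. For $k\ge5$, this is twice the exponent at which nibble and random greedy arguments stop. We repair a random greedy matching by a signed combination of edges, and use an entropy argument to make the negative edges removable.
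\end{abstract}
\maketitle

\section{Introduction}

R\"odl's solution~\cite{Ro} of the Erd\H os--Hanani problem led Frankl and R\"odl~\cite{FR} and Pippenger to a general principle: regular hypergraphs with small codegrees have almost-perfect matchings. How small the leftover can be made has been studied ever since. For $d$-regular $k$-uniform hypergraphs with $k\ge3$ and codegrees at most $\delta d$, work of Alon, Kim and Spencer~\cite{AKS}, Kostochka and R\"odl~\cite{KR} and Vu~\cite{Vu} gives an uncovered proportion of about $\delta^{1/(k-1)}$.

This is the \emph{nibble barrier}: in a random vertex set of that density, the degrees have fallen to $\delta d$. For $k\ge4$ and $d$ not too small in terms of the order, Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} increased the exponent by about $k^{-3}$. Gould and Kelly~\cite{GK} obtained better bounds when more is known about higher codegrees.

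Many applications, such as designs of high girth, need the matching to avoid certain submatchings. A \emph{conflict system} for a hypergraph $\cH$ is a hypergraph $\cC$ with vertex set $E(\cH)$. Its edges are called \emph{conflicts}, and a subset of $E(\cH)$ is \emph{$\cC$-free} if it contains no conflict. Glock, Joos, Kim, K\"uhn and Lichev~\cite{GJKKL} and, independently, Delcourt and Postle~\cite{DP} found conditions that guarantee a $\cC$-free almost-perfect matching; see also Joos, Mubayi and Smith~\cite{JMS}. When the codegrees save a factor $d^\eps$, the uncovered proportion is $d^{-\eps^3}$ in~\cite[Theorem~1.3]{GJKKL}, and an unspecified small power of $1/d$ in~\cite{DP}.

We show that even with conflicts one can go well past the nibble barrier. Let $\cC^{(j)}$ consist of the conflicts of size $j$, let $N(e):=\{f:\{e,f\}\in\cC\}$, and let $\Delta_i$ denote the largest number of edges containing $i$ given vertices. Set
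\[\gamma=\gamma(k):=\min\Big\{\frac12,\frac2{k-1}\Big\}.\]

\begin{theorem}\label{main}
For all $k,\ell\ge2$ and $\eps,\alpha>0$, there exists $d_0$ such that the following holds for all $d\ge d_0$. Let $\cH$ be a $k$-uniform hypergraph on $n$ vertices with all degrees $(1\pm d^{-\eps})d$ and $\Delta_2(\cH)\le d^{1-\eps}$. Let $\cC$ be a conflict system for $\cH$ whose conflicts have between $2$ and $\ell$ elements, such that
\begin{itemize}
\item $\Delta_1(\cC^{(j)})\le\ell d^{j-1}$ for $2\le j\le\ell$;
\item $\Delta_{j'}(\cC^{(j)})\le d^{j-j'-\eps}$ for $2\le j'<j\le\ell$;
\item $|\{f\in N(e):v\in f\}|\le d^{1-\eps}$ for all edges $e$ and vertices $v$;
\item $|N(e)\cap N(f)|\le d^{1-\eps}$ for all disjoint edges $e,f$.
\end{itemize}
Then $\cH$ has a $\cC$-free matching that misses at most $d^{-\gamma\eps+\alpha}n$ vertices.
\end{theorem}

These are the hypotheses of~\cite[Theorem~1.3]{GJKKL}, except that $\eps$ need not be small and, as in~\cite{DP}, $n$ is unrestricted. For $k\ge5$, our uncovered proportion is the square of the nibble barrier, up to a factor $d^{o(1)}$. For every $k\ge4$, the exponent $\gamma$ exceeds the one obtained without conflicts in~\cite{KKMO}.

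\subsection{Proof overview}
We first run a random greedy process until the uncovered proportion $p$ is close to the nibble barrier. As in the online algorithm of Blikstad, Svensson, Vintan and Wajc~\cite{BSVW}, the edges are reweighted so that their weights are martingales. Each vertex takes part only during a random time window. This plays the role of the random vortex of Sah, Sawhney and Simkin~\cite{SSS} and makes the matching spread.

Next we write the uncovered set, up to a small error, as a difference of two collections of edges. The basic move adds one edge and subtracts another that meets it. It corrects $k$ defects and creates only $k-2$ new ones, and such moves exist until the defects have density about $\delta^\gamma$. Shortening sparse vectors by means of edges is also used to bound locally correctable codes; see~\cite{AG}.

The edges we subtract are usually not in the matching. We therefore build the matching in several stages and subtract only one Poisson sample from each. The leftover of a stage has little entropy. Hence the stage can be rerun so that it covers the same vertices and contains all but about $p^2n$ edges of the sample. To prevent the new outcome from conflicting with later stages, we confine it to a sparse set of \emph{ghost} edges, which later stages treat as if they had been chosen. Finally, we show that the added edges rarely conflict with each other.

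\subsection{An application}
The following is a quantitative improvement of~\cite[Theorem~1.4]{GJKKL}.

\begin{corollary}\label{cor}
Fix $c>0$, $\ell\ge2$ and $s>t\ge2$, and let $\gamma=\gamma\big(\binom st\big)$ and $0<\eps\le\gamma$. Let $G$ be a $t$-graph on $m$ vertices, and let $\mathcal K$ be a family of $s$-cliques of $G$ covering each edge $(1\pm m^{-\eps})cm^{s-t}$ times. Then $\mathcal K$ contains an edge-disjoint family that covers all but an $m^{-\eps+o(1)}$ proportion of $E(G)$ and in which, for $2\le j\le\ell$, any $j$ cliques span more than $(s-t)j+t$ points.
\end{corollary}

\section{Notation and tools}

We identify hypergraphs with their edge sets and write $C-e$ for $C\setminus\{e\}$. For a weight function $\lambda$, let $\lambda^S:=\prod_{a\in S}\lambda_a$. Multisets are integer vectors, $\|\cdot\|$ is the $\ell^1$-norm, and $\partial M$ is the degree vector of a multiset $M$ of edges. The random multiset $\Po(x)$ has independent Poisson multiplicities with means $x_a$. Entropy $H$ and mutual information $I$ use natural logarithms. A random $X\in\mathbb Z^n$ with $\E\|X\|\le m$, where $m\ge n/d$, has entropy $O(m\log d)$.

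We use Freedman's inequality~\cite{Fr}: for a martingale starting at $0$ with upward jumps at most $a$, the probability of reaching $t$ while its predictable quadratic variation is at most $b$ is at most $\exp(-t^2/(2b+2at))$.

Suppose that $F$ is a function of independent variables indexed by $w$, and that $F-F_w$ does not depend on the $w$-th variable. Then, for $q\ge2$,
\begin{equation}\label{burk}
\|F-\E F\|_{L^q}\le q^{O(1)}\Big\|\Big(\sum\nolimits_wF_w^2\Big)^{1/2}\Big\|_{L^q}.
\end{equation}
Indeed, the Doob martingale of $F$ has increments $\E_{\le w}F_w-\E_{<w}F_w$, and \eqref{burk} follows from the square function inequality and the dual Doob inequality (see~\cite{Bu}).

A random set $S$ is \emph{$\lambda$-spread} if $\bP[R\subseteq S]\le\lambda^R$ for all $R$. The next lemma is the density-restoring partition of G\"o\"os, Pitassi and Watson~\cite{GPW}.

\begin{lemma}\label{kernel}
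For a random subset $S$ of a finite set with positive weights $\lambda$, there is a \emph{kernel} $R=R(S)\subseteq S$ such that, given $R$, the set $S\setminus R$ is $\lambda$-spread, and $H(R)\le\E\log(1/\lambda^R)+1$.
\end{lemma}
\begin{proof}
Let $A_1$ be the sure event. While $\bP[A_i]>0$, choose a maximal $R_i$ with $\bP[R_i\subseteq S\mid A_i]\ge\lambda^{R_i}$. Put $R:=R_i$ on $A_i\cap\{R_i\subseteq S\}$, and let $A_{i+1}$ be the rest of $A_i$. The sets $R_i$ are distinct, and maximality gives spreadness. Moreover, $\bP[R=R_i]\ge\lambda^{R_i}\bP[A_i]$ and $\sum_i\bP[R=R_i]\log(1/\bP[A_i])\le\int_0^1\log(1/x)\,dx=1$.
\end{proof}

We also need a form of the spread lemma of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ}. The proof follows Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}.

\begin{lemma}\label{cover}
Let $\Omega$ be a random object and suppose that $S=S(\Omega)$ is $\lambda$-spread, where $\lambda\le1/4$. Let $W$ be the union of $m$ independent sets, each containing every $a$ independently with probability $4\lambda_a$. Then $\Omega$ and $W$ can be coupled so that $\E|S\setminus W|\le2^{-m}\E|S|$.
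\end{lemma}
\begin{proof}
Let $m=1$. Take $W$ independent of $\Omega$, let $\Omega'$ be a conditionally independent copy of $\Omega$ given $S\cup W$, and put $S':=S(\Omega')$. The law of $S\cup W$ has density $Z(U)=\E[\one_{S\subseteq U}/(4\lambda)^S]$ with respect to that of $W$, so $\E\log Z(S\cup W)\ge0$. If $\mu$ is the law of $S$, then
\[\E\big[Z(S\cup W)\,4^{|S\cap S'|}2^{-|S|}\big]=\sum_{S,S'}\mu(S)\mu(S')\,2^{-|S|}/\lambda^{S\cap S'}\le1.\]
By Jensen's inequality, $\E|S\cap S'|\le\E|S|/2$. As $S'\setminus W\subseteq S\cap S'$, the pair $(\Omega',W)$ is as required. Given $W$, the set $S'\setminus W$ is $\lambda$-spread because it lies in $S$. So we may iterate.
\end{proof}

\section{An extension of the main theorem}

We prove the following statement, in which the conflict degrees may be as large as $cd^{j-1}\log d$ for a small $c>0$.

\begin{theorem}\label{general}
For all $k,\ell\ge2$ and $0<\alpha\le1/(10k)$, there exists $C_0$ such that the following holds for all $d\ge3$, $\Gamma\ge1$ and $\delta\in(0,1)$. Let $\cH$ be a $k$-graph on $n$ vertices with all degrees between $(1-\delta^\gamma)d$ and $d$ and with $\Delta_2(\cH)\le\delta d$. Let $\cC$ be a conflict system whose conflicts have between $2$ and $\ell$ elements, such that
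\begin{enumerate}[label=\textup{(C\arabic*)}]
\item $\Delta_1(\cC^{(j)})\le\Gamma d^{j-1}$ for all $j$;
\item $\Delta_{j'}(\cC^{(j)})\le\delta d^{j-j'}$ for $2\le j'<j$;
\item $|\{f\in N(e):v\in f\}|\le\delta d$ for all $e$ and $v$;
\item $|N(e)\cap N(f)|\le\delta d$ for all disjoint $e,f$.
\end{enumerate}
Then $\cH$ has a $\cC$-free matching that misses at most $(\mathrm e^\Gamma\log d)^{C_0}\delta^{\gamma-2\alpha}n$ vertices.
\end{theorem}

Theorem~\ref{main} follows by taking $\delta=d^{-\eps}$ and $\Gamma=\ell$, with $(1+d^{-\eps})d$ in place of $d$.

For Corollary~\ref{cor}, let $\cH$ have vertex set $E(G)$ and one edge for each clique in $\mathcal K$. Let $\cC$ consist of the minimal forbidden edge-disjoint families. By the counts in~\cite[Section~9]{GJKKL}, there are no conflicts of size~$2$, (C1) holds with $\Gamma=O(1)$, and all codegrees save a factor $\Omega(m)$. So we may take $\delta=O(m^{-\eps/\gamma})$.

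\section{Constructing the initial matching}

\subsection{The setting}
Assume the hypotheses of Theorem~\ref{general}. We may assume that every conflict is a matching. Let $k':=\max\{2,k-1\}$ and
\[u:=1/d,\quad L:=\mathrm e^\Gamma\log d,\quad\theta:=\delta^\gamma,\quad\xi:=\delta^{\gamma-2\alpha},\quad p:=\delta^{1/k'-\alpha},\quad\eta:=\delta/p^{k'}=\delta^{k'\alpha}.\]
We write $X\lesssim Y$ for $X\le L^{O(1)}Y$, where implicit constants depend only on $k,\ell,\alpha$. Our aim is a leftover $\lesssim\xi n$. The theorem is trivial unless $L^{C_0}\xi<1$. So we may assume that $d$ is large and that all fixed positive powers of $\delta$ that occur are much smaller than $L^{-O(1)}$. Note that $u\le\delta\le\min\{\theta^2,\eta^2\}$, $\theta\le p$ and $n\ge1/(2\delta)$.

For a random variable $X$, we write $X\prec Y$ if, for every fixed $A$, we have $X\le L^{O_A(1)}Y$ with probability at least $1-\exp(-\log^Ad)$. Events of probability at most $d^{O(1)}\exp(-\log^2d)$ are \emph{negligible}. Each local quantity below is at most $d^{O(1)}$ and involves $d^{O(1)}$ edges. Hence we take union bounds freely, and ignore negligible events in expectations.

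Let $\kappa(e,f):=\sum_Su^{|S|}$, summed over all $S\subseteq\cH\setminus\{e,f\}$ such that $S\cup\{e\}$ and $S\cup\{f\}$ are conflicts. By (C1) and (C2), the sets with $|S|\ge2$ contribute $\lesssim\delta$ to $\sum_fu\kappa(e,f)$. By (C1) and (C3), so do the terms with $|S|=1$ and $f\cap e\ne\emptyset$. If $f\cap e=\emptyset$, the sets with $|S|=1$ contribute at most $\delta$ to $\kappa(e,f)$, by (C4). Thus $F_e:=\{f:\kappa(e,f)>\eta\}$ satisfies
\begin{equation}\label{Fe}u|F_e|\lesssim\delta/\eta\le\eta\end{equation}
(compare~\cite[Lemma~8.5]{GJKKL}).

Call a conflict $C\ni e$ \emph{bad for $e$} if $C-e$ contains distinct $f,f'$ with $f'\in F_f$. By (C2) and \eqref{Fe}, $\sum_e\sum_{C\text{ bad for }e}u^{|C|}\lesssim\delta^2n/\eta$. After deleting $\lesssim\delta dn$ edges of $\cH$, we may therefore assume that
\begin{equation}\label{bad}\sum\nolimits_{C\text{ bad for }e}u^{|C|-1}\le\eta\quad\text{for all }e\in\cH.\end{equation}
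Let $d(v)$ be the new degree of $v$, and call $v$ \emph{normal} if $ud(v)\ge1-2\theta$. All but $\lesssim\theta n$ vertices are normal.

\subsection{Time windows}
Let
\[\Lambda:=\lceil\log_2d\rceil,\quad r:=k^2\Lambda,\quad K:=\exp(2^\ell\Gamma+3),\quad\sigma:=1/(20r\Lambda K(12\Lambda)^k).\]
There are $r+1$ \emph{stages}, with weights $\sigma_1=\dots=\sigma_r=\sigma$ and $\sigma_{r+1}=1-r\sigma$. Stage $i$ consists of consecutive \emph{phases} $b$, each lasting one unit of time. Their weights $\pi_b$ are the numbers $(\sigma_i/\Lambda)(1-1/\Lambda)^m$, $m=0,1,\dots$, that are at least $2p$. Each of the first $r$ stages is followed by a \emph{ghost interval} of length one. The total time is $t_*\lesssim1$.

Every vertex independently receives the \emph{label} $b$ with probability $\pi_b$, and no label with the remaining probability. If $v$ has label $b$, and $b'\ge b$ is a phase of the same stage with $2^{b-b'-1}\pi_{b'}\ge p$, then $v$ is \emph{eligible} in $b'$ and $a_v(b'):=2^{b-b'-1}$. Otherwise $a_v(b'):=0$. A vertex is eligible in at most $\Lambda$ phases, so
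\[\bar a_b:=\E a_v(b)\ge\pi_b/2\quad\text{and}\quad\bP[v\text{ is eligible in }b]\le3\Lambda\pi_b.\]

We regard $a_v$ as a function of time that vanishes on ghost intervals. Put $B_v(t):=1-\int_0^ta_v$ and $B_v:=B_v(t_*)$. At the end of a phase $b$ in which $v$ is eligible, $B_v(t)=a_v(b)$. Hence $B_v\ge p/\pi_b$ for every such phase, while $B_v\le12p/\pi_b$ if $b$ is the label of $v$. It follows that
\[p_*:=\E B_v=1-\sum\nolimits_b\bar a_b\quad\text{satisfies}\quad p\le p_*\lesssim p.\]

For an edge $e$, let $A_e(b):=\bar a_b^{\,1-k}\prod_{v\in e}a_v(b)$. Let $\lambda_{e,b}:=2^kKu\,\bar a_b^{\,1-k}$ if all vertices of $e$ are eligible in $b$, and $\lambda_{e,b}:=0$ otherwise. For the ghost interval $b$ after stage $i$, let $\lambda_{e,b}$ be $20\Lambda$ times the sum of these numbers over stage $i$. Let $\lambda_e$ be the sum of all $\lambda_{e,b}$.

By the choice of $\sigma$, the ghost intervals contribute at most $u$ to $\E\lambda_e$. Given the label of at most one vertex of $e$, the expectation of $\lambda_e$ is $\lesssim u$. We always have
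\begin{equation}\label{crude}\lambda_e\lesssim u\eta/\delta\le\eta.\end{equation}

\subsection{The algorithm}
Given the labels, take for each edge $e$ and each phase or ghost interval $b$ an independent Poisson process of unit intensity on $b\times[0,\lambda_{e,b}]$. Let $Y$ be the set of edges with at least one point. An edge $e$ \emph{rings} at time $t$ if it has a point $(t,s)$ with $s\le x_e(t-)$, where $x_e$ is defined below.

Edges that ring during a phase are added to $M$ and \emph{cover} their vertices. Edges that ring during a ghost interval cover nothing. An edge $e$ is \emph{blocked} once all edges of $C-e$ have rung for some conflict $C\ni e$. It is \emph{available} while it is unblocked and its vertices are uncovered.

To each of the properties ``$e$ is unblocked'', ``$v$ is uncovered'' and ``$e$ is available'' we attach a weight, denoted $c_e(t)$, $y_v(t)$ and $Z_e(t)$ respectively. While the property holds, its weight is $\exp(\int_0^t\beta)$, where $\beta$ is the total rate of the rings that would destroy it. Afterwards the weight is $0$.

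In addition, we \emph{cut off} $c_e$, setting it to $0$ forever, if it reaches $K$. We cut off $y_v$ if $y_v(t)B_v(t)$ reaches $2$, and we cut off $Z_e$ together with $c_e$ or any $y_v$ with $v\in e$. Apart from these downward jumps, the weights are martingales, and $Z_e\le c_e\prod_{v\in e}y_v$. The rates are
\[x_e(t):=uZ_e(t)A_e(b)\ \text{ in a phase }b,\qquad x_e(t):=\lambda_{e,b}\ \text{ in a ghost interval }b.\]
The cut-offs ensure that $uZ_e(t)A_e(b)\le\lambda_{e,b}$ at all times up to the end of phase $b$.

The set $M$ is a matching. Let $M_i$ be its part from stage $i$, and let $W_i$ be the set of edges that ring in the following ghost interval. Let $h$ be the indicator function of the vertices left uncovered, which we call \emph{holes}.

\section{Bounding local interactions}

Let $\omega_f:=u+\lambda_f+\one_{f\in Y}$. Put $\chi(e,e):=0$ and
\[\chi(e,g):=\sum_{C\ni e,g}\omega^{C-e-g}\ \text{ for }e\ne g,\qquad\chi^+(e,g):=\chi(e,g)+\one_{e\cap g\ne\emptyset},\]
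where $C$ always ranges over conflicts. A ring of $g$ can block $e$ only if $\chi(e,g)\ge1$, and can make $e$ unavailable only if $\chi^+(e,g)\ge1$.

\begin{lemma}\label{local}
Fix edges $e,f$, a vertex $v$, sets $R,F\subseteq\cH$ with $R\ne\emptyset$, and a family $\cC'$ of conflicts containing $e$. Then the following holds.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item $\sum_g\omega_g\chi^+(e,g)\prec1$.
\item $\sum_{g\notin R:\,v\in g}\sum_{C\supseteq R\cup\{g\}}u\,\omega^{(C\setminus R)-g}\prec\delta$. If $|R|\ge2$, the condition $v\in g$ may be dropped.
\item $\sum_{g\in F}\lambda_g\prec\eta+u|F|$ and $\sum_{C\in\cC'}\sum_{g\in C-e}\lambda_g\omega^{C-e-g}\prec\eta+\sum_{C\in\cC'}u^{|C|-1}$.
\item $\sum_g\lambda_g\chi(e,g)\chi^+(f,g)\prec\eta+\kappa(e,f)$. If $e\cap f=\emptyset$, then $\chi(e,g)$ may be replaced by $\chi^+(e,g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use moments, as in~\cite[Section~6]{GJKKL}. The \emph{status} of an edge consists of the labels of its vertices and of whether it lies in $Y$. Suppose that $X$ is a sum of nonnegative terms, each determined by the status of $O(1)$ edges. Suppose also that $X$ has conditional expectation $\lesssim m$ given any status of any set $A$ of $\lesssim1$ edges. Expanding $X^q$ and conditioning on one term after another gives $\|X\|_{L^q}\lesssim m$ for $q=\log^{O(1)}d$. Hence $X\prec m$.

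So condition on the status of such a set $A$. Only $\lesssim\delta d$ edges have two vertices in $\bigcup A$. By \eqref{crude}, the conditional expectations of $\lambda_g$ and $\omega_g$ are therefore
\[\lesssim u+\nu_g\quad\text{and}\quad\lesssim u+\nu_g+\one_{g\in A},\]
respectively, where $\nu\ge0$ and $\|\nu\|\lesssim\eta$. Expectations factorise over disjoint edges, and hence over a conflict. We expand the resulting products. An edge that receives the factor $u$ is \emph{free}. The other edges may be treated as \emph{fixed}, since their factors have total mass $\lesssim1$.

By (C1) and (C2), summing over the free edges of a conflict gives $\lesssim1$ if at least one edge is fixed. It gives $\lesssim\delta$ if at least two edges are fixed and at least one is free. This proves (L1) and (L3). It also proves (L2), except when $|R|=1$ and all other edges are free. In that case use (C3) if $|C|=2$, and use (C2) for each of the at most $d$ edges $g\ni v$ if $|C|\ge3$.

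In (L4), the terms that involve an intersection sum to $\prec\eta$, by \eqref{crude}, (L2) and the codegree bound. It remains to bound $\sum_{g,C}\lambda_g\omega^{C-e-g}\chi(f,g)$. Condition in addition on the status of $C-e$. Then the expectation of $\chi(f,g)$ is $\lesssim\eta+m$, where $m\lesssim1$ counts the conflicts $C'\ni f,g$ with $C'-f\subseteq A\cup(C-e)$. The term $\eta$ contributes $\lesssim\eta$ in total. So do the terms in which $g$ receives $\nu_g$, or in which $C-e-g$ has a fixed edge.

Thus we may assume that $C-e$ is free. First sum over $U:=(C'-f)\cap(C-e)$, which contains $g$, using the conflict $C'$. Then sum over the rest of $C$. The first sum gains a factor $\delta$ unless $U=C'-f$, and the second does so unless $U=C-e$. The remaining terms give $\kappa(e,f)$.
\end{proof}

\section{Tracking key random variables}

\begin{lemma}\label{cutoff}
For each edge $e$ and vertex $v$, the event that $c_e$ or $y_v$ is cut off is negligible. If $v$ is normal, then $h(v)\le4B_vy_v(t_*)$ outside a negligible event.
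\end{lemma}
\begin{proof}
Let $m_f(t):=1$ if $f$ has rung by time $t$. Otherwise, let $m_f(t)$ be $uZ_f(t)\int_t^{t_*}A_f$ plus the integral of the remaining ghost rate of $f$; then $m_f(t)\le\lambda_f\le1$. Each $m_f$ is a supermartingale bounded by $\omega_f$.

Let $\Psi(t)$ be the sum of $m(t)^{C-e}$ over the conflicts $C\ni e$ for which some edge of $C-e$ has not yet rung. Let $\tilde\beta$ be the rate at which conflicts leave this sum. Then $\log c_e(t)\le\int_0^t\tilde\beta$. We bound the initial value, the drift and the martingale part of $\Psi+\int\tilde\beta$.

As $\E m_f(0)\le2u$, we have $\E\Psi(0)\le2^\ell\Gamma$. The terms that depend on the label of $w$ have sum $F_w\le\sum_{f\ni w}\lambda_f\chi(e,f)$. By (L2) and \eqref{crude}, $F_w\prec\eta$, and $\sum_wF_w\prec1$ by (L1). So \eqref{burk} gives $|\Psi(0)-\E\Psi(0)|\prec\sqrt\eta$.

When $g$ rings, $m_g$ does not decrease and no other $m_f$ increases. So positive drift arises only when two factors of a product drop together. The total drift is thus at most
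\[\sum_{C\ni e}\ \sum_{\substack{f,f'\in C-e\\f\ne f'}}\lambda_f\lambda_{f'}\,\omega^{C-e-f-f'}\sum_g\lambda_g\chi^+(f,g)\chi^+(f',g)\prec\eta.\]
Here we used (L4) and (L1) for the conflicts that are not bad for $e$, and (L4), (L3) and \eqref{bad} for the others.

Every product in $\Psi$ contains an edge that has not rung. Hence upward jumps are $\prec\eta$, by \eqref{crude} and (L2) with $R=\{e,g\}$. The downward jump caused by $g$ is at most $\sum_f\lambda_f\chi(e,f)\chi^+(f,g)\prec\eta+\kappa(e,g)$. So the jump is $\prec\eta$ for $g\notin F_e$ and $\prec1$ for all $g$. The jumps weighted by $\lambda_g$ have sum $\prec1$ by (L1), and $\sum_{g\in F_e}\lambda_g\prec\eta$ by \eqref{Fe} and (L3). Thus the quadratic variation is $\prec\eta$. By Freedman's inequality, $\int\tilde\beta\le2^\ell\Gamma+2<\log K$ outside a negligible event.

Now condition on the label of $v$, and let $v$ be eligible in $b$. Until the end of phase $b$, and stopping just before $y_v$ vanishes, consider
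\[Q_b(t):=\sum_{e\ni v}\frac{uZ_e(t)}{y_v(t)}\prod_{w\in e-v}\frac{a_w(b)}{\bar a_b}.\]
Apart from cut-offs, this is a martingale whose jumps are caused by edges $g\not\ni v$. The term of $e$ is at most $\lambda_{e,b}\lesssim u/\pi_b^{k-1}$. By (L2) and the codegree bound, the jumps are $\prec\delta/\pi_b^{k-1}$, and by (L1) so is the quadratic variation. In the same way, \eqref{burk} applies to $Q_b(0)$, which has mean $ud(v)$, with $\sum_wF_w^2\prec\delta/\pi_b^{k-1}$.

Since $\delta/\pi_b^{k-1}\le\eta(p/\pi_b)^2\le\eta B_v^2$, outside a negligible event we have $Q_b\le ud(v)+B_v/4$ throughout. During phase $b$ we have $(1/y_v)'=-a_v(b)Q_b$. Hence $1/y_v(t)\ge B_v(t)-B_v/4$, and $y_v$ is not cut off.

As all cut-offs are now known to be negligible, we also obtain $Q_b\ge ud(v)-B_v/4$. For a normal hole $v$, this gives $1/y_v(t_*)\le B_v+2\theta+B_v/4\le4B_v$.
\end{proof}

By Lemma~\ref{cutoff}, each edge lies in $M$ with probability $u(1-p_*)$, up to a negligible error. Hence
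\begin{equation}\label{holes}\E\|h\|\lesssim pn.\end{equation}
Since $M$ is $\cC$-free, this proves Theorem~\ref{general} for $k\le3$, where $p\le\xi$. \emph{From now on $k\ge4$}, so that $p^2\le\xi$.

\begin{lemma}\label{holespread}
Let $S$ be a matching and let $U$ be a set of normal vertices not covered by $S$, where $|S|,|U|\le\ell$. Then $\E[h^U\one_{S\subseteq Y}]\lesssim p^{|U|}u^{|S|}$.
\end{lemma}
\begin{proof}
Condition on the labels and on the points of the edges in $S$. The product $\prod_{v\in U}y_v$ has positive drift only because of edges that meet $U$ twice. By \eqref{crude}, their total rate is $\lesssim\eta$. So the product has conditional expectation at most $2$ at time $t_*$. Now use Lemma~\ref{cutoff}, and note that the variables $B_v$ with $v\in U$ and the events $f\in Y$ with $f\in S$ are independent.
\end{proof}

For $i\in[r]$, let $b_i$ be the first phase of stage $i$, and let $t_i$ be a deterministic time in it, to be chosen in Section~\ref{sec:remove}. Define
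\[\rho_i(v;t):=y_v(\min\{t,t_i\})\frac{a_v(b_i)}{\bar a_{b_i}},\qquad\rho_0(v;t):=1-\sum_{f\ni v}\Big(\one_{f\in M(t)}+uZ_f(t)\int_t^{t_*}A_f\Big).\]
Apart from cut-offs, these are martingales, and $|\rho_0|\prec1$. We omit $t$ when $t=t_*$; thus $\rho_0=h$. The functions $\rho_1,\dots,\rho_r$ have disjoint supports, on which $1\le\rho_i\lesssim1$.

\begin{lemma}\label{regular}
Fix $t$ and $i_2,\dots,i_k\in\{0,\dots,r\}$, at most one of which is $0$. Let
\[S_w(t):=\frac1{(k-1)!}\sum_{\substack{(v_2,\dots,v_k):\\e=\{w,v_2,\dots,v_k\}\in\cH}}u\,c_e(t)\prod_{a=2}^k\rho_{i_a}(v_a;t).\]
Then $\sum_w\E|S_w(t)-s|\lesssim\theta n$, where $s=p_*$ if some $i_a$ is $0$, and $s=1$ otherwise.
\end{lemma}
\begin{proof}
A ring of $g$ changes $\rho_i(v;\cdot)$ by $\lesssim J(g,v):=\one_{v\in g}+\sum_{f\ni v}\lambda_f\chi^+(f,g)$. By (L1), $\sum_vJ(g,v)\prec1$ and $\sum_g\lambda_gJ(g,v)\prec1$. So the jump of $S_w$ is
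\[\prec\sum_{e\ni w}u\Big(\chi(e,g)+\sum_{v\in e-w}J(g,v)\Big)\prec\delta,\]
and the jumps weighted by $\lambda_g$ have sum $\prec1$. Hence the martingale part has variance $\lesssim\delta$.

Drift arises only when two factors jump together. Then some $\rho_{i_a}(v;\cdot)$ jumps, while $g$ blocks $e$ or meets $e-v$. For fixed $v$ and $g$, there are $\prec\delta d$ such edges $e\ni v$. So the expected absolute drift, summed over $w$, is $\lesssim\delta n$.

Resampling the label of $v'$ changes $\rho_i(v;0)$ by $\lesssim\one_{v=v'}+\sum_{f\ni v,v'}(\lambda_f+\lambda_f')$, where $\lambda'$ denotes the new values. The sum of this bound over $v$ is $\prec1$, and its sum over $v'$ has mean $\lesssim1$. So $S_w(0)$ changes by $\prec\delta$, and the Efron--Stein inequality gives $\operatorname{Var}S_w(0)\lesssim\delta$.

Finally, $\E\rho_i(v;0)=1$ for $i\ge1$, and $\E\rho_0(v;0)=1-ud(v)(1-p_*)$. At time $0$, the factors of a term are independent, except for the contribution to $\rho_0(v;0)$ of the $O(\delta d)$ edges $f\ni v$ that meet $e-v$. This contribution has mean $\lesssim\delta$. The lemma follows, since $\sum_v(1-ud(v))\lesssim\theta n$ and $\sqrt\delta\le\theta$.
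\end{proof}

\section{Removing random edges}\label{sec:remove}

Let $J:=\lfloor\sigma/(8k\Lambda p_*)\rfloor$, so that $1/J\lesssim p$ and $J\le1/p\lesssim pn$. The \emph{past} of stage $i$ consists of all labels and all points before that stage. An \emph{alternative} to $M_i$ is a possible outcome of stage $i$ with the same past. The pigeonhole step below is in the spirit of the correlation rounding of Raghavendra and Tan~\cite{RT}.

\begin{lemma}\label{remove}
For each $i\in[r]$, the time $t_i$ can be chosen so that the following holds. Let $c\le1/(4J)$ be a constant, and suppose that, given the whole process, $z$ has law $\Po(c\,x(t_i))$. Then there is a random set $M_i^\circ\subseteq M_i\cup W_i$, contained in an alternative to $M_i$, such that
\[\E\|\partial M_i^\circ+\partial z-\partial M_i\|\lesssim\xi n.\]
\end{lemma}
\begin{proof}
All entropies and informations are conditional on the past, and averaged over it. Cut the first phase of the stage into $J$ equal intervals, and let the rest of the stage be interval $J+1$. Let $\Xi_m$ be the set of points in interval $m$. Given the past, the $\Xi_m$ are independent. Let $\hat\lambda_{(e,m)}$ be the expected number of points of $e$ in $\Xi_m$, and say that $(e,m)$ rings if $e$ rings in interval $m$. Let $D$ be the set of holes whose label lies in stage $i$. By \eqref{holes}, $H(D)\lesssim pn$.

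\emph{Choosing $t_i$.} We apply Lemma~\ref{kernel} repeatedly with weights $3\hat\lambda$. Given the past and $D$, let $R_1$ be the kernel of the set of ringing pairs. Let $\cG_1$ consist of the past, $D$ and $R_1$. For $m\le J$, given $(\cG_m,\Xi_m)$, let $R_{m+1}$ be the kernel of the set of ringing pairs that have index greater than $m$ and lie in no earlier kernel. Put $\cG_{m+1}:=(\cG_m,\Xi_m,R_{m+1})$, $R:=\bigcup_mR_m$ and $\iota_m:=I(\Xi_m;\cG_m)$.

By the chain rule and independence,
\[I(\Xi_{>m};\cG_{m+1})\le I(\Xi_{\ge m};\cG_m)-\iota_m+H(R_{m+1}\mid\cG_m,\Xi_m).\]
Summing over $m$ gives
\[\sum_{m\le J+1}\iota_m\le H(D)+\E\log(1/\hat\lambda^R)-\E|R|\log3+J+1.\]
On the other hand, $\cG_m$ determines the pairs of $R$ with index $m$, and forces $\Xi_m$ to have a point for each of them. So $\sum_m\iota_m\ge\E\log(1/\hat\lambda^R)$. It follows that $\E|R|\lesssim pn$. As the nonzero values of $\hat\lambda$ are at least $d^{-2}$, also $\sum_m\iota_m\lesssim pn$. Hence some $m\le J$ satisfies
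\[\iota_m+\E|R_{m+1}|\lesssim pn/J\lesssim p^2n.\]
Let $t_i$ be the start of interval $m$.

\emph{Rerunning the stage.} Let $z'$ be the set of edges $e$ that have a point of height at most $x_e(t_i)$ in $\Xi_m$. During the first phase, $x_e\lesssim u$ is a martingale apart from cut-offs, and it drops to $0$ at rate $\prec1$. So $\E|x_e(t)-x_e(t_i)|\lesssim u/J$ throughout interval $m$. Thus $z'$ differs from the set of edges ringing in that interval by $\lesssim p^2n$ edges in expectation.

Put $\mu_e:=1-\exp(-x_e(t_i)/J)$. Given $\cG_m$, reveal $z'$ one edge at a time, and let $q_e$ be the conditional probability that $e\in z'$. Writing $\mathrm{KL}$ for the relative entropy of two Bernoulli laws, we have $\E\sum_e\mathrm{KL}(q_e\|\mu_e)\le\iota_m$ and
\[(\mu/2-q)_++(q-2\mu)_+\le4\big(q\log(q/\mu)-q+\mu\big)\le4\,\mathrm{KL}(q\|\mu).\]
Each $e$ lies in $z$ with probability at most $\mu_e/2$. Let $W'$ contain each $e$ independently with probability $2\mu_e$. Coupling edge by edge, we can make $z$ and $W'$ independent given $\cG_m$, in such a way that $z\subseteq z'\subseteq z\cup W'$ fails for only $\lesssim p^2n$ edges in expectation. This bound includes repeated edges of $z$.

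Next sample $\Xi_m$ and $R_{m+1}$ from their conditional law given $\cG_m$ and $z'$. Given $\cG_{m+1}$, the edges that ring later in the stage and lie in no kernel are spread with weights $3\sum_b\lambda_{e,b}$, where $b$ ranges over stage $i$. By Lemma~\ref{cover} with $\Lambda$ rounds, we can couple the rest of the stage with a set $W''$, independent of everything so far given the labels, that contains all but $n/d$ of these edges in expectation. By the choice of the ghost rates, $W'\cup W''$ can be enlarged to a set $W$ such that $(\cG_m,z,W)$ has the same law as $(\cG_m,z,W_i)$.

Identify these two triples. The stage just constructed then yields an alternative $M_i'$. It shares with $M_i$ the set $D$, the edges chosen before $t_i$, and $R_1,\dots,R_m$. In particular, $\partial M_i'=\partial M_i$. Moreover, $z\subseteq M_i'\subseteq z\cup M_i\cup W_i$ holds up to $\lesssim\xi n$ edges in expectation. Take $M_i^\circ:=(M_i'\setminus z)\cap(M_i\cup W_i)$.
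\end{proof}

\section{Cancelling the holes}

In this section we work conditionally on the whole process. Expected errors are also averaged over the process, except in Lemma~\ref{poisson}.

\subsection{Moves}
Let $j:=\lceil k/2\rceil$. A \emph{single move} is an ordered edge, called \emph{negative}. Its first $j$ vertices are \emph{inputs}, its other vertices are \emph{outputs}, and its weight is $\psi=u$.

A \emph{double move} consists of a negative and a \emph{positive} ordered edge that meet exactly in their common first vertex, together with a number $a\in\{j,k-j\}$. The next $a$ vertices of the negative edge and the next $k-a$ vertices of the positive edge are inputs. The remaining $k-2$ vertices are outputs, and the weight is $\psi=u^2$.

The moves containing a given vertex have total weight $O(1)$. For two given vertices the weight is $O(\delta)$. For three given vertices, the moves in which they do not lie in one edge have weight $O(\delta^2)$. Call a set of inputs and outputs of a move \emph{balanced} if it has at most $k$ elements, with at most $j$ in each edge. The inputs form a balanced set, and so do the outputs. Since $\delta\le\theta^2$ and $\delta\le\theta^{(k-1)/2}$, for $s\ge2$,
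\begin{equation}\label{balanced}
\text{the moves in which $s$ given vertices form a balanced set have weight }O(\theta^{\max\{2,s-1\}}).
\end{equation}

\begin{lemma}\label{poisson}
Let $\xi\le\tau\lesssim p$, let $X\lesssim\tau\psi$ be an intensity on moves, and let $z\sim\Po(X)$. Let $\partial'$ count, at each vertex, either the inputs or the outputs. Suppose that $0\le\nu\lesssim\tau$, and that $\nu\ge\tau$ on the support of $\partial'X$. Put $\mathcal E:=\xi n+\|\partial'X-\nu\|$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a coupling of $z$ with $T\sim\Po(\nu)$ such that $\E\|\partial'z-T\|\lesssim\mathcal E$.
\item If $\partial'$ counts inputs, there is also a set $z^\circ\subseteq z$ with $\E\|z-z^\circ\|\lesssim\mathcal E$ that is $\hat\psi$-spread given $T$. Here $\hat\psi=L^{O(1)}\tau^{1-I}\psi$ for a move with $I$ inputs.
\end{enumerate}
\end{lemma}
\begin{proof}
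(i) Call the vertices counted by $\partial'$ \emph{ports}, and order the ports of each move. For $s\in[0,1]$, let $T_s:=\partial'\Po((1-s)X)+P$, where $P\sim\Po(s\nu)$ is independent. Let $F$ be $1$-Lipschitz for $\|\cdot\|$, and put $D_vF(T):=F(T+\one_v)-F(T)$. Adding the ports of a move one at a time and using Poisson size-biasing gives
\[\frac d{ds}\E F(T_s)=\sum_v\E\Big[D_vF(T_s)\Big(\nu_v-\sum_{f\text{ with port }v}X(f)\prod_{\substack{w\text{ port of }f\\\text{before }v}}\frac{P_w}{s\nu_w}\Big)\Big].\]
The inner sum has mean $\partial'X(v)\lesssim\tau$. Two of its products with $a\ge1$ common factors have covariance $O((s\tau)^{-a})$. So by \eqref{balanced}, its variance is $\lesssim(\theta/s)^2$ whenever $s\tau\ge\theta$. Hence the derivative is $\lesssim\|\partial'X-\nu\|+n\min\{\tau,\theta/s\}$ in absolute value. Integrate, and apply Kantorovich--Rubinstein duality.

(ii) Let $s:=1/(2\log d)$. Split $z=z^1+z^2$ by placing each move in $z^2$ with probability $s$, independently of everything else. By the proof of (i), we can couple $\partial'z^2$ with some $P\sim\Po(s\nu)$ independent of $z^1$, so that $T^1:=\partial'z^1+P$ satisfies $\E\|T-T^1\|\lesssim\mathcal E$.

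Let $z^*$ consist of the moves of $z^1$ all of whose inputs have multiplicity one in $T^1$. Then $\E\|z^1-z^*\|\lesssim\tau^2n\lesssim\mathcal E$. If $R$ is a set of moves and the vector $t$ equals $1$ on their inputs, two uses of size-biasing give
\[\bP[R\subseteq z^1,\ T^1=t]\le X^R\,\bP[T^1=t-\partial'R]\le X^R\,\bP[T^1=t]\prod_{v\in\partial'R}(s\nu_v)^{-1}.\]
So given $T^1$, the set $z^*$ is $\psi_0$-spread for some $\psi_0=L^{O(1)}\tau^{1-I}\psi$. As $\tau\ge\xi$, we have $d^{-2}\le\psi_0\le1/20$.

Let $R$ be the kernel of the support of $z$ given $T$, with weights $\hat\psi:=20\psi_0$, and let $R^*:=R\cap z^*$. By spreadness and the choice of $s$,
\[H(R^*\mid T^1)\ge\E\log(1/\psi_0^{R^*})\ge\E\log(1/\psi_0^R)-\E|R|-L^{O(1)}\mathcal E.\]
Describing $T-T^1$, then $R$, and then the subset $R^*$ gives
\[H(R^*\mid T^1)\le L^{O(1)}\mathcal E+\E\log(1/\psi_0^R)-\E|R|\log20+\E|R|\log2.\]
Hence $\E|R|\lesssim\mathcal E$. Let $z^\circ$ be the support of $z$ without $R$. Repeated moves account for a further $\lesssim\tau^2n$.
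\end{proof}

\subsection{The chains}
For an ordering $(v_1,\dots,v_k)$ of an edge $e$, define
\[X[i_1,\dots,i_k](v_1,\dots,v_k):=\frac{u\,c_e(t_*)}{(k-1)!}\prod_a\rho_{i_a}(v_a),\qquad q_i(v_1,\dots,v_k):=\frac{x_e(t_i)}{(k-1)!\,\bar a_{b_i}}.\]
Both are $\lesssim u$, and the first vanishes on blocked edges. Write $\approx$ between two random vectors if their expected $\ell^1$-distance is $\lesssim\xi n$.

By Lemma~\ref{regular}, the $a$-th marginal of $X[i_1,\dots,i_k]$ is $\approx\rho_{i_a}$ if no other index is $0$, and $\approx p_*\rho_{i_a}$ if exactly one other index is $0$. All marginals of $q_i$ are $\approx\rho_i$. For this, apply Lemma~\ref{regular} at time $t_i$. If all vertices of $e$ have label $b_i$, then $Z_e(t_i)$ differs from $c_e(t_i)\prod_{v\in e}y_v(t_i)$ only through edges that meet $e$ twice, and hence by a factor $1\pm L^{O(1)}\delta$.

We build one \emph{chain} for each $m\in\{2,\dots,k\}$. Give it its own $k\Lambda$ stages among the first $r$, denoted $(m,1),(m,2),\dots$. Put $\rho^m:=(j\rho_{(m,1)}+(k-j)\rho_{(m,2)})/k$.

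\emph{Layer $0$.} Start with
\[X_0(v_1,\dots,v_k):=\frac{u\,c_e(t_*)}{(k-1)!}\,h(v_1)\prod_{m=2}^k\rho^m(v_m).\]
Its marginals are $\approx h$ and $\approx p_*\rho^m$. Set $X_0$ to zero if $v_1$ is not normal, or if for some $m\ge2$ the $m$-th marginal at $v_m$ exceeds $2p_*\rho^m(v_m)$. Then scale it down at each $v_1$ where the first marginal exceeds $1$. These changes preserve the approximations.

Each hole $v$ now independently chooses at most one ordered edge starting at $v$, with probabilities $X_0$. These edges are positive, and $v_2,\dots,v_k$ are their outputs.

We claim that the multiset of $m$-th vertices can be coupled to be $\approx T_0\sim\Po(p_*\rho^m)$. Let $\mu_v(w)\lesssim\delta$ be the probability that $v$ chooses $w$ as its $m$-th vertex. Let $U_s$ keep each chosen vertex with probability $1-s$ and add an independent $\Po(sp_*\rho^m)$. Let $U_s^v$ omit the choice of $v$. For $F$ as above,
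\[\frac d{ds}\E F(U_s)=\sum_wp_*\rho^m(w)\,\E D_wF(U_s)-\sum_{v,w}\mu_v(w)\,\E D_wF(U_s^v).\]
By size-biasing and the Cauchy--Schwarz inequality, the total variation distance between $U_s$ and $U_s^v$ is at most
\[\Big(\sum_w\frac{\mu_v(w)^2}{sp_*\rho^m(w)}\Big)^{1/2}\lesssim\Big(\frac\delta{sp}\Big)^{1/2}.\]
Since $\sum_v\mu_v\approx p_*\rho^m$, integration and \eqref{holes} prove the claim.

\emph{Later layers.} Given layer $0$, the chains are built independently, so we drop $m$ from the notation. Let
\[\tau_1:=p_*/k,\qquad\tau_2:=2(k-j)\tau_1/k,\qquad\tau_{s+1}:=(1-2/k)\tau_s\quad(s\ge2).\]
There is a layer $z_s\sim\Po(X_s)$ for each $s$ with $\tau_s\ge\xi$, so there are fewer than $k\Lambda$ layers.

Layer $1$ consists of single moves, with $X_1:=\tau_1q_1$. For $s\ge2$, layer $s$ consists of double moves. A move with number $a$, edges $f^-,f^+$ and common vertex $v$ has intensity
\[\tau_s\,q_s(f^-)\,X[s,\underbrace{s-1,\dots,s-1}_{k-a},s+1,\dots,s+1](f^+)\big/\rho_s(v),\]
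divided by the number of possible values of $a$. Then $X_s\lesssim\tau_s\psi$, and the intensity of the negative edges is $\approx\tau_sq_s$. The input and output intensities are
\[\approx\tfrac k2\tau_s(\rho_{s-1}+\rho_s)\qquad\text{and}\qquad\approx\tfrac k2\tau_{s+1}(\rho_s+\rho_{s+1}).\]

We glue the couplings from Lemma~\ref{poisson} in the order $T_0,z_1,T_1,z_2,\dots$, where $T_s\sim\Po(\frac k2\tau_{s+1}(\rho_s+\rho_{s+1}))$ for $s\ge1$. That is, we sample $(z_s,z_s^\circ)$ given $T_{s-1}$ by the input coupling, and then $T_s$ given $z_s$ by the output coupling. Layer $1$ is slightly different: it acts only on the part of $T_0$ in stage $1$, and the independent part in stage $2$ passes unchanged into $T_1$.

We call the elements of the $T_s$ \emph{tokens}. Give a token of $T_s$ the sign $-$ if it lies in stage $s$, and the sign $+$ otherwise. Up to $\approx$, the degree vector of the positive edges of layer $s$ minus that of its negative edges is the signed version of $T_s$ minus that of $T_{s-1}$. The last $T_s$ is $\approx0$. So if $E^+$ and $E^-$ are the multisets of all positive and all negative edges, including layer $0$, then
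\begin{equation}\label{identity}\partial E^+-\partial E^-\approx h.\end{equation}

\subsection{Conflicts between positive edges}

\begin{lemma}\label{self}
After deleting $\lesssim\xi n$ edges from $E^+$ in expectation, there is no conflict $C$ with a subset $R\subseteq E^+$ such that $|R|\ge2$ and $C\setminus R\subseteq Y$.
\end{lemma}
\begin{proof}
Call the edges of layer $0$ and the moves of all later layers \emph{nodes}. A token is \emph{sound} if it has multiplicity one, is an output of exactly one node of the layer producing it, and is an input of exactly one node of the layer consuming it. Joining these two nodes defines a multigraph $G$ of maximum degree at most $2k$.

A node is \emph{faulty} if one of its inputs or outputs is not a sound token, or if it lies in some $z_s-z_s^\circ$. By Lemma~\ref{poisson} and since $\tau_s^2\lesssim\xi$, there are $\lesssim\xi n$ faulty nodes in expectation. Given everything sampled earlier, the sets $z_s^\circ$ of the different chains are independent and $\hat\psi$-spread.

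Within any $O(1)$ consecutive layers, the numbers $\tau_s$ (with $\tau_0:=p_*$) have the same order, which we denote by $\tau$. The moment argument of Lemma~\ref{local} applies to each $T_s$. Indeed, given that a set $A$ of $\lesssim1$ vertices lies in $T_s$, the vertices occur independently with probabilities $\lesssim\tau+\one_A$.

\emph{Step 1: short cycles.} By \eqref{balanced}, the total $\hat\psi$-weight of the moves with all inputs in $T_{s-1}$ is $\prec1$ if one input is prescribed. It is $\prec\theta/\tau$ if two inputs are prescribed.

Let $b:=20^{\ell^2+1}\lceil1/\alpha\rceil$. Consider a cycle of non-faulty nodes of length at most $b$ whose last layer is $s$, and condition on everything sampled before layer $s$. The cycle enters and leaves each of its nodes in layer $s$ through two inputs. Once it has left, there are $O(1)$ choices for the token through which it next returns. We may therefore choose a first token and then these nodes in order. Each has one prescribed input, and the last has two. So the expected number of such cycles is $\lesssim\tau n\cdot\theta/\tau=\theta n$.

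Delete the positive edges of all nodes within distance $b$ of such a cycle or of a faulty node. This removes $\lesssim\xi n$ edges in expectation.

\emph{Step 2: ancestries.} Let $s_0\ge1$ and $t=O(1)$. An \emph{ancestry} of a potential token $w$ of $T_{s_0+t}$ consists of a move in layer $s_0+t$ with output $w$, a move in the previous layer producing each of its inputs, and so on, ending in distinct tokens of $T_{s_0}$. Let $\phi_t(w)$ be the sum, over all ancestries, of the product of the weights $\hat\psi$. We claim that
\begin{equation}\label{mix}\phi_t(w)\prec\tau\quad\text{if }t\ge1/\alpha.\end{equation}

Condition on $A\subseteq T_{s_0}$. We show by induction that the conditional expectation of $\phi_t$ is $\lesssim\tau+\nu_t$, where $\|\nu_t\|\lesssim1$ and $\|\nu_t\|_\infty\lesssim\tau+\delta^{2\alpha t}$. For $t=0$, take $\nu_0=\one_A$.

For the induction step, expand $\sum_f\hat\psi(f)\prod_v(\tau+\nu_t(v))$, where $f$ ranges over the moves with output $w$ and $v$ over their inputs. The term without $\nu_t$ is $\lesssim\tau$. By \eqref{balanced}, the terms with $a\ge1$ factors $\nu_t$ have total mass $\lesssim(\theta/\tau)^{a-1}\le1$ when summed over $w$. If $a=1$, their value at $w$ is $\lesssim\delta\le\tau$. If $a\ge2$, bound one factor by $\|\nu_t\|_\infty$, choosing it in the same edge as $w$ if possible. The other $a-1$ inputs and $w$ form a balanced set. So the value at $w$ is $\lesssim(\theta/\tau)^{a-1}\|\nu_t\|_\infty\lesssim\delta^{2\alpha}\|\nu_t\|_\infty$. This proves \eqref{mix}.

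We also use ancestries that go back to layer $0$, whose nodes are weighted by $X_0$. Since the output marginals of $X_0$ are $\lesssim p_*$, these have total weight $\lesssim\tau$ at every bounded depth.

\emph{Step 3: counting.} Suppose that $C$ and $R$ are as in the statement and that $R$ survived Step 1. \emph{Mark} one node for each edge of $R$. By the pigeonhole principle, there is $b'=20^i\lceil1/\alpha\rceil$ with $0\le i\le\ell^2$ such that no distance in $G$ and no difference of layers between two marked nodes lies in $(b',20b']$.

Being at distance at most $b'$ then partitions the marked nodes into \emph{clusters}. Differing by at most $b'$ in layer partitions them into \emph{groups}, each of which is a union of clusters. The \emph{hull} of a cluster is the tree formed by the shortest paths between its nodes.

For a group whose first layer is $s$, let $s_0:=s-2b'-1$. Take each input of a hull node that does not correspond to an edge of the hull. Trace its ancestry back to $T_{s_0}$, or to layer $0$ if $s_0<1$. By Step 1 and the choice of $b'$, these ancestries and the hulls are disjoint and contain no faulty node. Different groups use disjoint ranges of layers. Ancestries that end in $T_{s_0}$ have depth at least $b'\ge1/\alpha$.

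There are $\lesssim1$ choices for the layers and the shapes of the hulls, so fix them. Expose the groups in order, and use spreadness in each layer. By Step 2, summing over each ancestry contributes a factor $\lesssim\tau$. Put $\psi:=X_0/p_*$ for nodes of layer $0$. A hull node would then contribute $\lesssim\tau\psi$ if all its inputs carried ancestries, and each edge of the hull removes one ancestry. As a tree has one more node than edges, $c$ given hulls occur with probability
\[\lesssim p^c\prod_{f\text{ in a hull}}\psi(f),\]
up to a negligible term. For every kind of node, the sum of $\psi$ with one prescribed input or output is $\lesssim1$.

Suppose first that $c\ge2$. Working outwards from a marked node in each hull, sum over everything except the edges of $R$. We are left with $p^2$ times a factor $\lesssim u$ for each edge of $R$. For an edge of layer $0$ there is an additional factor $h(v)/p$, where $v$ is a normal vertex of that edge. By Lemma~\ref{holespread}, the expected number of pairs $(C,R)$ is $\lesssim p^2\sum_Cu^{|C|}\lesssim p^2n$.

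Now suppose that $c=1$. The hull has at least two nodes, and its leaves are marked. Summing over all nodes except one leaf gives $\lesssim pn$. The positive edge of that leaf must complete a conflict with the other edges of $R$ and with edges of $Y$. By (L2), there are $\prec\delta d$ such edges through any given vertex. So the leaf contributes $\prec\delta/p$, and the expected number of pairs is $\lesssim\delta n$.

Deleting one edge of $R$ for every pair $(C,R)$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{general}}

Recall that $k\ge4$. Each stage $i\le r$ supplies the negative edges of at most one layer. Given the process, these edges form a Poisson multiset with intensity $\approx\tau_sq_i$. Forgetting the orderings, we can couple it to be $\approx\Po(c\,x(t_i))$, where $c=k\tau_s/\bar a_{b_i}\le2k\Lambda p_*/\sigma\le1/(4J)$.

Let $M_i^\circ$ be given by Lemma~\ref{remove}. For the unused stages, including stage $r+1$, put $M_i^\circ:=M_i$. Let $E^\circ$ be what remains of $E^+$ after Lemma~\ref{self}, and let $M^*:=E^\circ+\sum_iM_i^\circ$. By \eqref{identity},
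\[\partial M^*\approx\partial E^++\partial M-\partial E^-\approx h+\partial M=\one.\]
Fix an outcome with $\|\partial M^*-\one\|\lesssim\xi n$. Deleting at most $\|\partial M^*-\one\|$ edges turns $M^*$ into a matching that misses $\lesssim\xi n$ vertices.

Suppose that this matching contains a conflict $C$. Every edge of every $M_i^\circ$ has rung, and in particular lies in $Y$. By Lemma~\ref{self}, at most one edge of $C$ comes from $E^\circ$. If exactly one does, then this edge was blocked. This is impossible, because positive edges satisfy $c_e(t_*)>0$.

So $C\subseteq\bigcup_iM_i^\circ$. Let $i$ be the largest index such that $M_i^\circ$ meets $C$. The edges of $C$ from earlier stages rang in the past of stage $i$. The other edges all ring in one possible run of stage $i$ with that past. The last of them to ring in that run would have been blocked, a contradiction.\qed

\section{Concluding remarks}

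We have not determined the optimal leftover. For small $\eps$, slightly unbalanced complete $k$-partite hypergraphs show that Theorem~\ref{main} cannot give less than $\Omega(d^{-\eps}n)$. We could neither prove nor disprove that $d^{-\eps+o(1)}n$ is always achievable. In our argument, the term $p^2n$ arises both in Lemma~\ref{remove} and in Lemma~\ref{self}, and the restriction $\gamma\le1/2$ comes from degree fluctuations.

A large further improvement would have consequences in coding theory. Let $\cH$ be an $(n,k,2)$-Steiner system whose edges span a subspace of $\mathbb F_2^n$ of codimension $m$, and let $U$ be a uniformly random vertex set. If a matching of $\cH[U]$ misses the set $S$, then $\one_U+\one_S$ lies in this subspace. So with probability at least $1/2$, every matching of $\cH[U]$ misses at least $(m-1)/\log_2(n+1)$ vertices.

With high probability, the degrees of $\cH[U]$ agree up to a factor $1\pm n^{-1/2+o(1)}$. For $k\ge6$, Theorem~\ref{general} therefore gives $m\le n^{1-2/(k-1)+o(1)}$. The dual code of $\cH$ is locally correctable with $q=k-1$ queries, and $1-2/q$ is the exponent in the bound of Kerenidis and de Wolf~\cite{KW} for even $q$. A version of Theorem~\ref{general} with $\gamma$ independent of $k$ would give $m\le n^{1-c}$ for an absolute constant $c>0$ and all $k$. As far as we know, this is open.

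\end{document}
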